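\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\He}{\mathrm{He}}
\newcommand{\bl}{{\boldsymbol{\ell}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\T}{\mathrm{T}}

\title{Signed cycles at every temperature: sharp disorder chaos and the spin glass regime of the Sherrington--Kirkpatrick model with Curie--Weiss interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

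\begin{abstract}
We study the Sherrington--Kirkpatrick model, and more generally mixed $p$-spin Ising models with a two spin term and no external field, at an arbitrary positive temperature. At high temperature the log partition function is known to be a sum of signed cycle counts, up to a vanishing error. We prove that at every temperature the same is true of its projection on polynomials of degree at most $n^c$ in the disorder, and we compute the coefficients from the Parisi measure. The underlying estimate has three further consequences. First, it gives the exact form of disorder chaos: the overlap between two systems with partially correlated disorders has order $n^{-1/2}$ and is asymptotically Gaussian, with an explicit variance. Second, the log partition function has variance $O(n^{1-c})$ for all these models. Third, a Curie--Weiss interaction of strength $|J|<1$ changes the log partition function by $O(1)$. Together with the recent limit theorem for $J=0$, this determines the free energy fluctuations of the Sherrington--Kirkpatrick model with Curie--Weiss interaction in its whole spin glass regime.
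\end{abstract}

\section{Introduction}

\subsection{The model description}
Let $g=(g_e)$ be independent standard Gaussian variables indexed by the sets $e\subset[n]$ with $|e|\ge2$. For $\sigma\in\{-1,1\}^n$ and $S\subset[n]$ write $\sigma_S=\prod_{i\in S}\sigma_i$. The mixed $p$-spin Hamiltonian and its mixture function are
\begin{equation}\label{eq:H}
H_n(\sigma)=\sum_e b_eg_e\sigma_e,\qquad b_e=\frac{\beta_{|e|}}{n^{(|e|-1)/2}},\qquad \xi(x)=\sum_{p\ge2}\frac{\beta_p^2}{p!}x^p .
\end{equation}
We assume only that $\beta_p\ge0$, $\xi(2)<\infty$ and $\beta:=\beta_2>0$. When $\beta_p=0$ for all $p\ge3$, this is the Sherrington--Kirkpatrick (SK) model at inverse temperature $\beta$, whose critical point is $\beta=1$. Adding a Curie--Weiss interaction with coupling constant $J$ gives
\[
Z_n(J)=\sum_\sigma\exp\Big\{H_n(\sigma)+\frac{\beta J}{2}M_n(\sigma)^2\Big\},\qquad M_n(\sigma)=\frac1{\sqrt n}\sum_{i=1}^n\sigma_i .
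\]
The Gibbs average is $\la\cdot\ra_J$, and we drop $J$ from the notation when $J=0$.

For the spherical SK model, Baik and Lee \cite{BL} found the fluctuations of $\log Z_n(J)$ in three regimes of $J\geq 0$: paramagnetic ($\beta<1$, $\beta J<1$), spin glass ($\beta>1$, $J<1$) and ferromagnetic ($J>\max(1,1/\beta)$). For Ising spins, Banerjee \cite{Ban} settled the paramagnetic regime, extending the theorem of Aizenman, Lebowitz and Ruelle \cite{ALR}. He showed that there $\log Z_n(J)$ is asymptotically an affine function of signed cycle counts, and hence a linear spectral statistic. (Our $\beta$ is twice his.) The proof is a second moment argument, which is not available for $\beta>1$. The purpose of this paper is to find what remains of the cycle expansion at low temperature.

We recall what is known outside the paramagnetic regime. For the SK model with $J=0$, Du and Huang \cite{DH} proved a central limit theorem at $\beta=1$. For $\beta>1$, Chatterjee's bound $\Var\log Z_n=O(n/\log n)$ \cite{Cha} was improved to $O(n^{7/15})$ by Aronow and Lopatto \cite{AL}, who used Lopatto's description of the Parisi measure \cite{Lop}. A preprint of OpenAI \cite{OAI} then showed that the variance has order $n^{1/3}$ and that there is a limit law. We know of no polynomial improvement on $n/\log n$ for general mixtures. Dey and Kang \cite{DK} showed that $\log Z_n(J)-\log Z_n$ is tight when $\beta J<1$. This covers only a part of the spin glass regime, and that part vanishes as $\beta\to\infty$. They also treated the ferromagnetic regime, assuming uniqueness of the magnetization up to sign. Pei \cite{Pei} proved that these two regimes meet at $J=1$.

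The variance is closely tied to disorder chaos. Let $g'=tg+\sqrt{1-t^2}\,g''$, where $g''$ is an independent copy of $g$. Sample $\sigma$ and $\sigma'$ independently from the Gibbs measures with disorders $g$ and $g'$, and put $R_t=n^{-1}\sum_i\sigma_i\sigma_i'$. For the SK model Chatterjee \cite{Cha} proved that $\E R_t^2\to0$ for fixed $t<1$, that $\E R_t^2$ increases with $t$, and that $\Var\log Z_n=\frac{\beta^2}2\int_0^1(n\E R_t^2-1)\,dt$. Thus \cite{OAI} gives $\E R_t^2=O(n^{-2/3})$, which is the best rate known to us for $\beta>1$. We show that the true order is $1/n$, and we find the limit law of $\sqrt nR_t$.

\subsection{Preliminary definitions}
Let $W$ be the symmetric matrix with $W_{ij}=g_{\{i,j\}}/\sqrt n$ and zero diagonal.

\begin{definition}[Signed cycles, \cite{Ban}]
For $k\ge2$ let
\[
C_{n,k}=\sum_{i_1,\dots,i_k\text{ distinct}}W_{i_1i_2}W_{i_2i_3}\cdots W_{i_ki_1}-(n-1)\mathbb I_{k=2}.
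\]
\end{definition}
These variables are centered and orthogonal, with $\E C_{n,k}^2\le2k$. Any finite number of them converge jointly to independent $N(0,2k)$ variables \cite[Proposition 4.1]{Ban}.

\begin{definition}[Parisi measure]
For a probability measure $\zeta$ on $[0,1]$ let $\Phi_\zeta$ solve
\[
\partial_s\Phi+\tfrac12\xi''(s)\big(\partial_x^2\Phi+\zeta[0,s](\partial_x\Phi)^2\big)=0,\qquad \Phi(1,x)=\log2\cosh x .
\]
The limiting free energy of \eqref{eq:H} in an external field $h$ is given by the Parisi formula \cite{Tal,Pan},
\begin{equation}\label{eq:parisi}
F(h)=\min_\zeta\Big\{\Phi_\zeta(0,h)-\frac12\int_0^1s\,\xi''(s)\,\zeta[0,s]\,ds\Big\}.
\end{equation}
The minimizer is unique \cite{ACu}. We denote it by $\mu$ when $h=0$, and set
\begin{equation}\label{eq:u}
\kappa(s)=\beta\int_s^1\mu[0,q]\,dq,\qquad u_\ell=(\ell+1)\int_0^1\kappa(s)^\ell\,ds\quad(\ell\ge0).
\end{equation}
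\end{definition}
The proof will show that $\kappa\le1$. We use the Chebyshev polynomials of the second kind, scaled so that $U_0=1$, $U_1(x)=x$ and $U_{\ell+1}=xU_\ell-U_{\ell-1}$. We write $\Pi_k$ for the orthogonal projection of $L^2$ onto polynomials in $g$ of degree at most $k$, and $(n)_k=n(n-1)\cdots(n-k+1)$. Matrix norms are operator norms.

\section{Main results}

\begin{theorem}\label{thm:cycles}
There are absolute constants $c,C>0$ such that the following hold for every mixture $\xi$.
\begin{enumerate}
\item (Approximation by signed cycles) There are numbers $u_{n,\ell}$, with $u_{n,\ell}\to u_\ell$ for each $\ell$, such that for large $n$ and all $\ell,k\le n^c$ we have $|u_{n,\ell}|\le C(\ell+1)$ and
\[
\E\Big(\Pi_k\log Z_n-\E\log Z_n-\sum_{j=2}^k\frac{\beta u_{n,j-1}}{2j}\,C_{n,j}\Big)^2\le n^{-1/4}.
\]
\item (Asymptotic normality of the noise stable part) For fixed $t\in[0,1)$,
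\[
\E[\log Z_n\mid g']-\E\log Z_n\stackrel d\to N\Big(0,\ \frac{\beta^2}2\sum_{k\ge2}\frac{u_{k-1}^2}{k}t^{2k}\Big).
\]
\item (Polynomial superconcentration) $\Var\log Z_n=O(n^{1-c})$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sharp disorder chaos]\label{thm:chaos}
For every mixture and every fixed $t\in[0,1)$,
\[
\sqrt n\,R_t\stackrel d\to N(0,v(t)),\qquad v(t)=\sum_{\ell\ge0}u_\ell^2\,t^\ell<\infty ,
\]
under the joint law of the disorders and the samples, and all moments converge. Moreover, for large $n$, we have $n\E R_t^2\le C(1-t)^{-3}$ for all $0\le t\le1-n^{-c/2}$.
\end{theorem}

\begin{theorem}[Curie--Weiss interaction]\label{thm:cw}
\leavevmode
\begin{enumerate}
\item For every mixture and $|J|<1$, the law of $M_n$ under $\E\la\cdot\ra_J$ converges, with all moments, to $N(0,\chi(J))$, where $\chi(J)=\int_0^1(1-J\kappa(s))^{-2}ds$.
\item For every mixture and $|J|<1$, the difference $\log Z_n(J)-\log Z_n$ is bounded in $L^1$, and
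\begin{equation}\label{eq:shift}
\E\log Z_n(J)-\E\log Z_n\to\frac\beta2\int_0^1\frac{J\,ds}{1-J\kappa(s)} .
\end{equation}
\item (Spin glass regime) For the SK model with $\beta>1$ and $|J|<1$, the variable $n^{-1/6}(\log Z_n(J)-\E\log Z_n(J))$ has a nondegenerate limit law that does not depend on $J$.
\item (Ferromagnetic regime) For the SK model with $J>\max(1,1/\beta)$, the variable $n^{-1/2}(\log Z_n(J)-\E\log Z_n(J))$ has a nondegenerate centered Gaussian limit.
\end{enumerate}
\end{theorem}

Part 3 takes the case $J=0$ from \cite{OAI}. Part 4 is included to complete the picture of Baik and Lee for Ising spins. It is a theorem of Dey and Kang \cite{DK}, and we only verify its hypothesis, with the help of \cite{Pei}. No other theorem here depends on the recent preprints mentioned above. We do not treat the line $J=1$ or zero temperature.

The numbers $u_\ell$ describe how a Gibbs sample is spread over the eigenvectors of $W$.

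\begin{theorem}[Spectral measure of a Gibbs sample]\label{thm:spec}
Let $\lambda_i,v_i$ be the eigenvalues and unit eigenvectors of $W$, and let $\sigma$ be a Gibbs sample. Then $n^{-1}\sum_i(\sigma\cdot v_i)^2\delta_{\lambda_i}$ converges weakly, in probability, to the measure on $[-2,2]$ with density
\[
\frac{\sqrt{4-x^2}}{2\pi}\int_0^1\frac{1-\kappa(s)^2}{(1-\kappa(s)x+\kappa(s)^2)^2}\,ds .
\]
\end{theorem}

\begin{remark}
For the SK model with $\beta<1$ we have $\mu=\delta_0$ and $u_\ell=\beta^\ell$. We recover the coefficients $\beta^k/2k$ and the shift $-\frac12\log(1-\beta J)$ of \cite{Ban}. For $\beta>1$ it is known that $\kappa(0)=1$ and $\mu[0,s]\asymp s$ near zero \cite[Section 1.2]{AL}. Hence
\[
u_\ell\asymp\sqrt\ell,\qquad v(t)\asymp(1-t)^{-2},\qquad\chi(J)\asymp(1-J)^{-3/2}\qquad(\ell\to\infty,\ t,J\uparrow1).
\]
In particular the threshold $J=1$ in Theorem \ref{thm:cw} is sharp. The cycles of each length contribute an amount of order one to $\Var\log Z_n$, so the cycle series has to be truncated or damped, as in Theorem \ref{thm:cycles}. A related divergence appears in the replica computation of Aspelmeier and Moore \cite{AM}.
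\end{remark}

\section{Proof techniques and related definitions}

We expand the correlations $\la\sigma_S\ra$ in Hermite polynomials, as in Chatterjee's spectral approach to chaos \cite{Cha}. The coefficients are indexed by hypergraphs. Integrating by parts on every edge turns a coefficient into a Gibbs cumulant, but the available bound on that cumulant grows factorially in the number of edges. We therefore integrate by parts only next to the branch points. The remaining edges form paths. Averaging over the labels of their vertices produces a random matrix whose norm is only linear in the length of each path, whatever the temperature. Each branch point then costs a power of the degree and gains a power of $n$. Components that are cycles gain nothing, and we control them by Bessel's inequality.

\begin{definition}
A \emph{hypergraph} $G$ assigns a multiplicity $G_e\in\{0,1,\dots\}$ to each $e\subset[n]$ with $|e|\ge2$. It is a \emph{graph} if all its edges have size $2$. Edges are counted with multiplicity. We write $|G|$ for the number of edges, $V(G)$ for the set of vertices of positive degree, and $S(G)$ for the set of vertices of odd degree. A \emph{cycle} is a connected graph with all degrees equal to $2$; a double edge is a cycle. A \emph{path system} is a vertex disjoint union of self-avoiding paths of positive length.

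Let $\cG_m$ be the set of hypergraphs with $|S(G)|=m$, and let $\cP_m\subset\cG_m$ consist of the path systems. Let $\cG_{m,K}\subset\cG_m$ consist of the hypergraphs with at most $K$ edges, all of size at most $K$.
\end{definition}

Let $\He_j$ be the monic Hermite polynomials. Put $\He_G=\prod_e\He_{G_e}(g_e)$ and $G!=\prod_eG_e!$, and define the monomial $g^G$ and the derivative $\partial^G$ in the same way. The functions $\He_G/\sqrt{G!}$ form an orthonormal basis of $L^2$. Changing the sign of all $g_e$ with $e\ni v$ multiplies $\la\sigma_S\ra$ by $-1$ if $v\in S$, and leaves it unchanged otherwise. This gauge symmetry gives
\begin{equation}\label{eq:exp}
\la\sigma_S\ra=\sum_{G:\,S(G)=S}f(G)\frac{\He_G}{\sqrt{G!}},\qquad f(G):=\frac{\E[\la\sigma_{S(G)}\ra\He_G]}{\sqrt{G!}} .
\end{equation}
The function $f$ is invariant under permutations of $[n]$. We have $|\la\sigma_S\ra|\le1$, $|\partial_e\la\sigma_S\ra|\le b_e$ and $\sum_{|e|>K}b_e^2\le n2^{-K}\xi(2)$. So Parseval's identity gives
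\begin{equation}\label{eq:crude}
\sum_{G\in\cG_m}f(G)^2\le n^m,\qquad\sum_{\substack{G\in\cG_m\text{ with an}\\ \text{edge of size}>K}}f(G)^2\le n^{m+1}2^{-K}\xi(2).
\end{equation}
Our central estimate says that in low degree only path systems matter.

\begin{proposition}\label{prop:main}
There are absolute constants $C,c_0>0$ such that for $n\ge n_0(\xi)$, $\log^2n\le K\le n^{c_0}$ and all $m\ge1$,
\[
\sum_{G\in\cG_{m,K}}f(G)^2\le K^{Cm}n^{m/2},\qquad\sum_{G\in\cG_{m,K}\setminus\cP_m}f(G)^2\le K^{Cm}n^{(m-1)/2}.
\]
\end{proposition}

The proof needs two lemmas. For a vector $\bl=(\ell_1,\dots,\ell_h)$ of nonnegative integers put $|\bl|=\sum_a\ell_a$. For $I\subset[n]$ let $T_{\bl,I}$ be the following matrix indexed by $[n]^h\times[n]^h$. Its $(\mathbf i,\mathbf j)$ entry is the sum of $\prod_eW_e$ over all families of $h$ vertex disjoint self-avoiding paths in $I$, where the $a$-th path goes from $i_a$ to $j_a$ and has length $\ell_a$. A path of length $0$ is a single vertex. We write $T_\bl=T_{\bl,[n]}$.

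\begin{lemma}\label{lem:path}
There is an absolute constant $C$ such that, for large $n$, $h+|\bl|\le n^{1/10}$ and $1\le q\le2\log n$,
\[
\big(\E\|T_{\bl,I}\|^q\big)^{1/q}\le\prod_{a=1}^hC(\ell_a+1).
\]
\end{lemma}
The proof is in Appendix \ref{app:path}. The log-concavity in the next lemma was used for the SK model by Aronow and Lopatto \cite{AL}.

\begin{lemma}\label{lem:conc}
Let $\sigma$ be a Gibbs sample and $Y=\varphi((g_e\sigma_e)_e)$. Under the joint law of $(g,\sigma)$, we have $\Var Y\le\E|\nabla\varphi|^2$ if $\varphi$ is a polynomial, and $\E e^{\lambda(Y-\E Y)}\le e^{\lambda^2L^2/2}$ for all real $\lambda$ if $\varphi$ is $L$-Lipschitz.
\end{lemma}
\begin{proof}
The partition function is unchanged when $g$ is replaced by $z=(g_e\sigma_e)_e$. Hence $z$ has density proportional to $\exp\{-|z|^2/2+\sum_eb_ez_e-\log Z_n\}$, with $Z_n$ evaluated at the disorder $z$. As $\log Z_n$ is convex in the disorder, both claims follow from the Bakry--\'Emery criterion \cite{BGL}.
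\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The letter $C$ denotes absolute constants. We take $c_0$ small, and $n$ so large that $K\ge\xi(1)$. Every hypergraph below has at most $K^2$ vertices.

\medskip\noindent\textbf{Step 1 (Cores).}
Call a hypergraph a \emph{core} if none of its components is a cycle. Every $G\in\cG_{m,K}$ is uniquely a vertex disjoint sum $Q+L$, where $Q\in\cG_{m,K}$ is a core and $L$ is a possibly empty union of vertex disjoint cycles. A \emph{type} $\tau$ is an orbit of such cores under permutations of $[n]$.

Let $\hat d_v$ be the degree of $v$ in $Q$, rounded up to an even number, and put
\[
r=\sum_{e\in Q}(|e|-2)+\sum_{v\in V(Q)}(\hat d_v-2).
\]
Thus $r\ge0$, with equality exactly when $Q$ is a path system. Since $\sum_v\hat d_v=m+\sum_{e\in Q}|e|$,
\begin{equation}\label{eq:euler}
|V(Q)|-\sum_{e\in Q}(|e|-1)=\frac{m-r}2 .
\end{equation}
Call a vertex of $Q$ \emph{special} if it has degree at least $3$ or lies in an edge of size at least $3$, and \emph{plain} otherwise. We have $\hat d_v\le2(\hat d_v-2)$ when $\hat d_v\ge4$, and $|e|\le3(|e|-2)$ when $|e|\ge3$. So the degrees of the special vertices sum to at most $6r$.

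Write $Q=D+P$, where $D$ consists of the edges containing a special vertex. Then $|D|\le6r$ and $\sum_{e\in D}|e|\le12r$. The edges of $P$ are simple. They arrange the plain vertices into $h$ disjoint paths, with lengths $\bl$ that may be zero. Each of the $2h$ ends either belongs to $S(Q)$ or is attached to an edge of $D$ of size $2$. Hence $2h\le m+6r$.

A type is determined by the number of special vertices, the list of edges among them, and the lengths and attachments of the $h$ paths. So there are at most $K^{C(m+r)}$ types with a given $r$. For each type define
\[
X_\tau=\frac1{|\tau|}\sum_{Q=D+P\in\tau}\frac{g^P\,\partial^D\la\sigma_{S(Q)}\ra}{\sqrt{Q!}} .
\]
Equivalently, this is the average over all injective labellings of one representative.

\medskip\noindent\textbf{Step 2 (The size of $X_\tau$).}
The derivative $\partial^D\la\sigma_S\ra$ is $\prod_{e\in D}b_e$ times the joint Gibbs cumulant of the $d=|D|+1$ variables $\sigma_S$ and $\sigma_e$, $e\in D$. By the formula for cumulants in terms of moments, this cumulant is a linear combination of averages $\la\sigma_S^{a_0}\prod_{e\in D}\sigma_e^{a_e}\ra$ over independent replicas $\sigma^1,\sigma^2,\dots$. The absolute values of the coefficients sum to at most $d^d$.

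Fix one such term, the replicas, and the labels of the special vertices. Let $I$ be the set of unused labels. As a function of the plain labels, the product of spins is $\pm\prod_{a\le h}x_a(i_a)y_a(j_a)$. Here $i_a,j_a$ are the ends of the $a$-th path, and $x_a,y_a$ are among the replicas. Multiplying by $g^P$ and summing over the plain labels gives
\[
\pm n^{|P|/2}(x_1\otimes\dots\otimes x_h)^\T\,T_{\bl,I}\,(y_1\otimes\dots\otimes y_h),
\]
which is at most $n^{|P|/2+h}\|T_{\bl,I}\|$ in absolute value. This bound does not depend on the replicas. The number of plain labellings is at least $\frac12n^{|P|+h}$, and $\beta_p^2\le\xi(1)K^p$ for $p\le K$. By Lemma \ref{lem:path} and Minkowski's inequality,
\[
\E X_\tau^2\le K^{C(m+r)}\,n^{-\sum_{e\in Q}(|e|-1)}.
\]
Since $|\tau|\le n^{|V(Q)|}$, the identity \eqref{eq:euler} and the count of types give
\begin{equation}\label{eq:X}
\sum_{\tau:\,r(\tau)=r}|\tau|\E X_\tau^2\le K^{C(m+r)}n^{(m-r)/2}.
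\end{equation}

Suppose now that $r=0$. Then $m=2h$, $D$ is empty, and
\begin{equation}\label{eq:Y}
X_\tau=\frac{n^{|\bl|/2+h}}{(n)_{|\bl|+h}}\la Y_\bl\ra,\qquad Y_\bl:=n^{-h}(\sigma^{\otimes h})^\T\,T_\bl\,\sigma^{\otimes h}.
\end{equation}
The variable $Y_\bl$ is a polynomial in $(g_e\sigma_e)_e$. Differentiating it deletes one of the $|\bl|$ edges and leaves $h+1$ paths, with lengths $\bl'$, say. Orient the two new paths away from the deleted edge. With $\mathbf e_i$ the coordinate vectors,
\[
\partial_{\{i,j\}}Y_\bl=\frac1{\sqrt n}\sum_{\bl'}\big(q_{\bl'}(i,j)+q_{\bl'}(j,i)\big),\quad
q_{\bl'}(i,j)=n^{-h}(\mathbf e_i\otimes\mathbf e_j\otimes\sigma^{\otimes(h-1)})^\T T_{\bl'}\sigma^{\otimes(h+1)},
\]
where the sum has $|\bl|$ terms. We have $\sum_{i,j}q_{\bl'}(i,j)^2\le\|T_{\bl'}\|^2$. Lemmas \ref{lem:conc} and \ref{lem:path} now give
\begin{equation}\label{eq:varY}
\Var\la Y_\bl\ra\le\Var Y_\bl\le\frac{(C|\bl|)^{Ch}}n,\qquad\text{and so}\qquad\sum_{\tau:\,r(\tau)=0}|\tau|\Var X_\tau\le K^{Cm}n^{m/2-1}.
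\end{equation}

\medskip\noindent\textbf{Step 3 (Adding the cycles).}
Consider all pairs $(\tau,L)$, where $L$ is a union of vertex disjoint cycles and $|Q|+|L|\le K$ for $Q\in\tau$. For a function $y$ of such pairs let $\|y\|^2=\sum_{\tau,L}|\tau|\,y(\tau,L)^2$. Put
\[
x(\tau,L)=\frac{\E[X_\tau\He_L]}{\sqrt{L!}},\qquad N^2=\sum_{G\in\cG_{m,K}}f(G)^2 .
\]
Using $z\He_j(z)=\He_{j+1}(z)+j\He_{j-1}(z)$ on $P$, and integrating by parts on $D$, we get
\begin{equation}\label{eq:prod}
x(\tau,L)=\frac1{|\tau|}\sum_{Q\in\tau}\ \sum_{B}w\,f(G),\qquad G=Q+L-2B,\quad w=\sqrt{\frac{G!}{Q!\,L!}}\ \prod_{e\in B}L_e .
\end{equation}
Here $B$ runs over sets of edges common to $P$ and $L$, and $G\in\cG_{m,K}$. Write $x=x_0+x_1$, where $x_0$ collects the terms with $V(Q)\cap V(L)=\emptyset$. We claim that
\begin{equation}\label{eq:coll}
\|x_1\|\le K^Cn^{-1/2}N .
\end{equation}

Call a vertex of $V(Q)\cap V(L)$ \emph{erased} if it lies on two edges of $B$, and a \emph{junction} otherwise. Erased vertices do not belong to $V(G)$, and junctions do. The set $B$ is a disjoint union of segments whose ends are junctions and whose interior vertices are erased. So every term of $x_1$ has a junction. Let $x_{j,a}$ collect the terms with $j\ge1$ junctions and $a\le K$ erased vertices. We make three observations about these terms.

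(i) \emph{The weight satisfies $w\le K^j$.} An edge contributes a factor different from $1$ only if it belongs to $L$ and joins two junctions. There are at most $j$ such edges, and each factor is at most $K$.

(ii) \emph{For fixed $(\tau,L)$ there are at most $K^{Cj}n^{-j-a}|\tau|$ pairs $(Q,B)$.} Label a representative of $\tau$ uniformly at random. Choose which of its vertices are junctions, and at each junction which edge of $P$, if any, belongs to $B$. This determines $B$. Next choose the labels of the junctions in $V(L)$, and the direction in which each segment starts along $L$. This determines the labels of the erased vertices. There are at most $K^{Cj}$ choices in all, and $j+a$ prescribed labels occur with probability $1/(n)_{j+a}\le2n^{-j-a}$.

(iii) \emph{A given $G$ arises from at most $K^{Cj}n^a$ triples $(Q,L,B)$.} Choose the junctions in $V(G)$, the ends and lengths of the segments, and the labels of the $a$ erased vertices. This determines $B$. It remains to split $G$ into $Q-B$ and $L-B$. At each junction, specify the one or two edges of $L-B$ through it. Any other vertex of $G$ has all its edges in the same part, so the splitting is determined on every component of $G$ that contains a junction. A component without junctions is a component of $Q$ or of $L$, and it belongs to $L$ exactly when it is a cycle.

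Apply the Cauchy--Schwarz inequality in \eqref{eq:prod} using (i) and (ii), and then sum over $(\tau,L)$ using (iii). This gives
\[
\|x_{j,a}\|^2\le K^{Cj}n^{-j-a}\sum_{Q,L,B}f(Q+L-2B)^2\le\Big(\frac{K^C}n\Big)^jN^2 .
\]
Summing the square roots over $j\ge1$ and $a\le K$ proves \eqref{eq:coll}.

\medskip\noindent\textbf{Step 4 (Conclusion).}
Fix $(\tau,L)$. A fraction $\pi\ge1/2$ of the cores $Q\in\tau$ are disjoint from $L$. By permutation invariance $f(Q+L)$ is the same for all of them, and $x_0(\tau,L)=\pi f(Q+L)$. Therefore
\[
\sum_{Q\in\tau\text{ disjoint from }L}f(Q+L)^2\le2|\tau|\,x_0(\tau,L)^2 .
\]
Bessel's inequality gives $\sum_Lx(\tau,L)^2\le\E X_\tau^2$ and $\sum_{L\ne\emptyset}x(\tau,L)^2\le\Var X_\tau$. Summing over all pairs and using \eqref{eq:coll},
\[
N\le\sqrt2\Big(\sum_\tau|\tau|\E X_\tau^2\Big)^{1/2}+K^Cn^{-1/2}N .
\]
The last term is at most $N/2$, so \eqref{eq:X} proves the first assertion. Path systems correspond to the pairs with $r(\tau)=0$ and $L=\emptyset$. Summing over all other pairs,
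\[
\sum_{G\in\cG_{m,K}\setminus\cP_m}f(G)^2\le4\sum_{r(\tau)\ge1}|\tau|\E X_\tau^2+4\sum_{r(\tau)=0}|\tau|\Var X_\tau+\frac{K^C}nN^2 .
\]
The second assertion follows from \eqref{eq:X}, \eqref{eq:varY} and the first.
\end{proof}

\section{Reduction to paths and asymptotics of their coefficients}

For a path system $G$ with lengths $\bl=(\ell_1,\dots,\ell_h)$ put $u_{n,\bl}=n^{|\bl|/2}f(G)$. For a single path we write $u_{n,\ell}$, and we set $u_{n,0}=1$. Since $f(G)=\E X_\tau$, the identity \eqref{eq:Y} and Lemma \ref{lem:path} show that for $|\bl|\le n^{c_0}$,
\begin{equation}\label{eq:un}
u_{n,\bl}=\frac{n^{|\bl|+h}}{(n)_{|\bl|+h}}\E\la Y_\bl\ra,\qquad|u_{n,\bl}|\le\prod_{a=1}^hC(\ell_a+1).
\end{equation}

\subsection{Moments of the overlap and of the magnetization}
For $x\in\{-1,1\}^n$ let $p_m(x)=m!\,n^{-m/2}\sum_{|S|=m}x_S$. One checks that
\[
p_{m+1}=M_n\,p_m-m\Big(1-\frac{m-1}n\Big)p_{m-1}.
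\]
So $p_m(x)$ is a monic polynomial of degree $m$ in $M_n(x)$, whose coefficients converge to those of $\He_m$. Let $\sigma\sigma'$ be the coordinatewise product, so that $M_n(\sigma\sigma')=\sqrt nR_t$.

\begin{lemma}\label{lem:mom}
Let $K=\lceil\log^2n\rceil$. For fixed $m=2h\geq2$, locally uniformly in $t\in[0,1)$ and $J\in(-1,1)$,
\begin{align*}
\E p_m(\sigma\sigma')&=(m-1)!!\sum_{|\bl|\le K}u_{n,\bl}^2\,t^{|\bl|}+o(1),\\
\E\la p_m(\sigma)\ra_J&=(m-1)!!\sum_{|\bl|\le K}u_{n,\bl}\,J^{|\bl|}+o(1),
\end{align*}
where $\bl\in\{1,2,\dots\}^h$. For fixed odd $m$ both expectations are $o(1)$.
\end{lemma}
\begin{proof}
By \eqref{eq:exp},
\begin{equation}\label{eq:pm}
\E p_m(\sigma\sigma')=m!\,n^{-m/2}\sum_{G\in\cG_m}t^{|G|}f(G)^2 .
\end{equation}
The terms outside $\cG_{m,K}$ contribute $o(1)$ by \eqref{eq:crude}. Those in $\cG_{m,K}\setminus\cP_m$ contribute $o(1)$ by Proposition \ref{prop:main}. For odd $m$ the set $\cP_m$ is empty. For $m=2h$ there are $(n)_{|\bl|+h}$ ordered systems of oriented paths with lengths $\bl$, and each element of $\cP_m$ is obtained $2^hh!$ times. Since $m!/(2^hh!)=(m-1)!!$, the first formula follows from \eqref{eq:un}.

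The Curie--Weiss term acts on the Gibbs measure by adding $J/\sqrt n$ to each $g_{\{i,j\}}$. Put $\lambda_J(G)=(J/\sqrt n)^{|G|}/\sqrt{G!}$ if $G$ is a graph, and $\lambda_J(G)=0$ otherwise. Then
\[
\E\la p_m(\sigma)\ra_J=m!\,n^{-m/2}\sum_{G\in\cG_m}f(G)\lambda_J(G).
\]
For $x$ uniform on $\{-1,1\}^n$, expanding the exponential shows that
\[
m!\,n^{-m/2}\sum_{G\in\cG_m}\lambda_J(G)^2=\E\Big[p_m(x)\exp\Big\{\frac{J^2}2\big(M_n(x)^2-1\big)\Big\}\Big].
\]
By Hoeffding's inequality this is bounded, locally uniformly in $|J|<1$. Now use the Cauchy--Schwarz inequality. The terms in $\cG_{m,K}\setminus\cP_m$ contribute $O(K^{Cm}n^{-1/4})$. For $|G|>K$ we have $|\lambda_J(G)|\le(|J|/J')^K\lambda_{J'}(G)$ whenever $|J|<J'<1$, so these terms contribute $o(1)$ by \eqref{eq:crude}. The path systems are counted as before.
\end{proof}

\begin{lemma}\label{lem:words}
For fixed $\bl$ and $\ell$,
\[
u_{n,\bl}=\prod_{a=1}^hu_{n,\ell_a}+o(1),\qquad u_{n,\ell}=\frac1n\E\la\sigma^\T U_\ell(W)\sigma\ra+o(1).
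\]
\end{lemma}
\begin{proof}
For graphs $G$ of bounded size, integration by parts gives $\E[\la\sigma_S\ra\He_G]=O(n^{-|G|/2})$. Expanding monomials in Hermite polynomials, we deduce that
\[
\E\Big[\la\sigma_{S(G)}\ra\prod_eW_e^{G_e}\Big]=O\big(n^{-\sum_e\lceil G_e/2\rceil}\big).
\]
If $G$ has $q$ components, then $|V(G)|$ is at most $q$ plus the number of distinct edges. So the sum of these expectations over all copies of $G$ is $O(n^q)$. It is $O(n^{q-1})$ unless $G$ is a forest with multiplicities at most $2$.

The difference $\prod_aY_{\ell_a}-Y_\bl$ is $n^{-h}$ times a sum over families of paths that are not disjoint. Their union has at most $h-1$ components, so this difference has mean $O(1/n)$. Each $Y_{\ell_a}$ has variance $O(1/n)$ by \eqref{eq:varY}, and is bounded in every $L^q$ by Lemma \ref{lem:path}. With \eqref{eq:un} this gives the first formula.

Next expand $n^{-1}\E\la\sigma^\T W^k\sigma\ra$ as a sum over walks of length $k$. Only walks on a tree that use each edge at most twice survive. The edges used once form a path, of length $\ell$ say. On the other edges $g_e^2=1+\He_2(g_e)$ may be replaced by $1$, with a total error $O(1/n)$. So each isomorphism class of such walks contributes $u_{n,\ell}+o(1)$. Recording the distance from the starting point identifies these classes with the nonnegative simple lattice paths of length $k$ from $0$ to $\ell$. By the recursion for $U_\ell$, their number is the coefficient of $U_\ell$ in $x^k$. Inverting this triangular relation gives the second formula.
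\end{proof}

\subsection{The limit of the coefficients}

\begin{proposition}\label{prop:coef}
For every $\ell$ we have $u_{n,\ell}\to u_\ell$. Moreover $\kappa\le1$.
\end{proposition}
\begin{proof}
\textbf{Step 1 (Generic mixtures).} Suppose that $\beta_p>0$ for all $p\ge2$. We use the following facts from \cite[Sections 2.4 and 3.7]{Pan}. The overlap array $(n^{-1}\sigma^a\cdot\sigma^b)_{a,b\ge1}$ converges in law under $\E\la\cdot\ra$. Its limit is also the limit of the overlap arrays of Ruelle cascades, with the diagonal set to $1$, whose finitely supported overlap laws $\zeta$ tend to $\mu$. (The Hamiltonian \eqref{eq:H} omits repeated indices. This changes covariances by $O(1)$, which affects neither the Parisi formula nor the Ghirlanda--Guerra identities from which these facts follow.)

Fix $J\in(-1,0)$. Let $x$ be uniform on $\{-1,1\}^n$ and independent of $g$, and let $z(\sigma)=M_n(x\sigma)$. By gauge symmetry,
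\[
\E\log Z_n(J)-\E\log Z_n=\E\log V_n,\qquad V_n=\la e^{\beta Jz^2/2}\ra\in(0,1].
\]
By the central limit theorem, $\E V_n^k=\E\la\det(I-\beta JR^{(k)})^{-1/2}\ra+o(1)$, where $R^{(k)}$ is the overlap matrix of $k$ replicas. Also $0\le-\log V_n\le\beta|J|\la z^2\ra/2$, which is bounded in $L^2$. Both statements hold as well for the variable $V_\zeta$ defined in the same way from a cascade, with $z$ a Gaussian field whose covariance is the overlap array. The method of moments and uniform integrability give $\lim_n\E\log V_n=\lim_{\zeta\to\mu}\E\log V_\zeta$.

By the recursion for cascades \cite[Section 2.3]{Pan}, $\E\log V_\zeta=\Psi(0,0)$, where
\[
\partial_s\Psi+\tfrac12\big(\partial_y^2\Psi+\zeta[0,s](\partial_y\Psi)^2\big)=0,\qquad\Psi(1,y)=\beta Jy^2/2 .
\]
The solution is $\Psi(s,y)=\frac12a(s)y^2+\frac12\int_s^1a$, with $a(s)=\beta J\big/\big(1-\beta J\int_s^1\zeta[0,q]\,dq\big)$. This proves \eqref{eq:shift} for $J\in(-1,0)$.

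On the other hand $\partial_J\E\log Z_n(J)=\frac\beta2\E\la M_n^2\ra_J$ and $M_n^2=1+p_2$. So Lemma \ref{lem:mom} gives, for every mixture and all $|J|<1$,
\begin{equation}\label{eq:series}
\E\log Z_n(J)-\E\log Z_n=\frac\beta2\sum_{\ell=0}^K\frac{u_{n,\ell}}{\ell+1}J^{\ell+1}+o(1).
\end{equation}
The coefficients are bounded by \eqref{eq:un}. Take any subsequence along which they all converge, and compare Taylor coefficients with \eqref{eq:shift}. The limit of $u_{n,\ell}$ must be $u_\ell$.

\medskip\noindent\textbf{Step 2 (All mixtures).} Let $H_n^*$ be an independent Hamiltonian of the form \eqref{eq:H}, with no two spin term and all other $\beta_p$ equal to $1$. Step 1 applies to $H_n+\sqrt\varepsilon H_n^*$, whose Gibbs average we denote by $\la\cdot\ra^\varepsilon$. The joint law of the disorder and a Gibbs sample in this model has relative entropy
\[
\E\la\sqrt\varepsilon H_n^*\ra^\varepsilon-\E\log\la e^{\sqrt\varepsilon H_n^*}\ra\le2\varepsilon n
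\]
with respect to the same law for $\varepsilon=0$. Here we used integration by parts for the first term and Jensen's inequality for the second.

If $\psi$ is $1$-Lipschitz, then $W\mapsto\psi(W)$ is $1$-Lipschitz in the Frobenius norm. So $Y=n^{-1}\sigma^\T\psi(W)\sigma$ is a $\sqrt{2/n}$-Lipschitz function of $(g_e\sigma_e)_e$. Lemma \ref{lem:conc} and the entropy inequality give
\[
|\E\la Y\ra^\varepsilon-\E\la Y\ra|\le\sqrt{8\varepsilon}.
\]
Take for $\psi$ a multiple of $U_\ell$, modified outside $[-3,3]$. The modification changes expectations by $o(1)$, because the tails of $\|W\|$ beyond $3$ are exponentially small. By Lemma \ref{lem:words} and Step 1, $\limsup_n|u_{n,\ell}-u_\ell^\varepsilon|\le C_\ell\sqrt\varepsilon$, where $u_\ell^\varepsilon$ is given by \eqref{eq:u} for the perturbed mixture. The functional in \eqref{eq:parisi} is jointly continuous in $(\varepsilon,\zeta)$ and has a unique minimizer. Hence $u_\ell^\varepsilon\to u_\ell$ as $\varepsilon\to0$, and $u_{n,\ell}\to u_\ell$.

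Finally \eqref{eq:un} gives $\int_0^1\kappa^\ell\le C$ for all $\ell$. Since $\kappa$ is continuous, $\kappa\le1$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
Let $K=\lfloor n^c\rfloor$, with $c\le c_0$ small. Put $a(G)=\E[\He_G\log Z_n]/\sqrt{G!}$. By gauge symmetry $a(G)=0$ unless $S(G)=\emptyset$. In that case, for any edge $e$ of $G$, we have $S(G-e)=e$, and integration by parts gives
\begin{equation}\label{eq:a}
a(G)=b_ef(G-e)/\sqrt{G_e}.
\end{equation}
If $G$ is a cycle of length $j\ge3$, this equals $\beta u_{n,j-1}n^{-j/2}$, and $G$ appears $2j$ times in $C_{n,j}$. If $G$ is a double edge, it equals $\beta u_{n,1}/(\sqrt2\,n)$. In both cases the cycles of length $j$ contribute exactly $\beta u_{n,j-1}C_{n,j}/(2j)$ to the Hermite expansion of $\log Z_n$.

For every other nonempty $G$ with $S(G)=\emptyset$ and $|G|\le K$, apply \eqref{eq:a} to a largest edge $e$. The hypergraph $G-e$ determines $G$. If $|e|\le K$ it belongs to $\cG_{|e|,K}$, and if $|e|=2$ it is not a path. By Proposition \ref{prop:main}, and Parseval's identity for $|e|>K$, the sum of $a(G)^2$ over these $G$ is at most
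\[
\frac{\beta^2}nK^{2C}n^{1/2}+\sum_{p=3}^K\frac{\beta_p^2}{n^{p-1}}K^{Cp}n^{p/2}+\sum_{|e|>K}b_e^2 .
\]
As $\beta_p^2\le\xi(1)K^p$ for $p\leq K$, this is at most $K^{C'}n^{-1/2}\le n^{-1/4}$ when $c$ is small. Together with \eqref{eq:un} and Proposition \ref{prop:coef}, this proves part 1.

Next, $\sum_G|G|\,a(G)^2=\E|\nabla\log Z_n|^2\le n\xi(1)$. So the degrees above $K$ contribute at most $n\xi(1)/K$ to the variance. By part 1 the other degrees contribute $O(K^2)$. This proves part 3.

Conditioning on $g'$ replaces $\He_G(g)$ by $t^{|G|}\He_G(g')$, and $t^{2K}n\to0$. So the variable in part 2 equals $\sum_{j=2}^Kt^j\beta u_{n,j-1}C_{n,j}(g')/(2j)$ up to $o(1)$ in $L^2$. By \eqref{eq:un} the tails of this series are small in $L^2$, uniformly in $n$. Part 2 follows from the joint normal limit of the signed cycles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chaos}]
By Lemma \ref{lem:words} and Proposition \ref{prop:coef}, $u_{n,\bl}\to\prod_au_{\ell_a}$. The bound \eqref{eq:un} allows us to pass to the limit in Lemma \ref{lem:mom}. So $\E p_m(\sigma\sigma')$ tends to $(m-1)!!\,(v(t)-1)^{m/2}$ for even $m$, and to $0$ for odd $m$. These are the expectations of $\He_m$ under $N(0,v(t))$. By induction on $m$, all moments of $\sqrt nR_t$ converge to those of this law, which proves the limit theorem.

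For the uniform bound use \eqref{eq:pm} with $m=2$, and take $K=\lfloor n^c\rfloor$. Proposition \ref{prop:main}, \eqref{eq:crude} and \eqref{eq:un} give
\[
n\E R_t^2\le1+C\sum_{\ell\ge1}(\ell+1)^2t^\ell+2K^{2C}n^{-1/2}+2nt^K+2n^22^{-K}\xi(2).
\]
The last three terms are $o(1)$ uniformly in $t\le1-n^{-c/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cw}]
Part 1 follows from Lemma \ref{lem:mom} exactly as above, since $\sum_{\ell\ge0}u_\ell J^\ell=\chi(J)$. Passing to the limit in \eqref{eq:series} gives \eqref{eq:shift}. The difference $\log Z_n(J)-\log Z_n$ has the sign of $J$, so its $L^1$ norm is the absolute value of its mean. This proves part 2.

The main theorem of \cite{OAI} states that, for the SK model with fixed $\beta>1$, the ratio $n^{-1/3}\Var\log Z_n$ has a finite positive limit, and $\log Z_n$, centered by its mean and divided by its standard deviation, has a nondegenerate limit law. Part 3 follows from this and part 2. Part 4 is proved in Appendix \ref{app:ferro}.
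\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
The support of $\mu$ contains $0$ \cite{ACp}, so $\kappa(s)<\kappa(0)\le1$ for $s>0$. For $0\le z<1$ and $|x|\le2$ we have $\sum_\ell(\ell+1)z^\ell U_\ell(x)=(1-z^2)/(1-zx+z^2)^2$. The $U_\ell$ are orthonormal for the semicircle law. Hence the integral of $U_\ell$ against the stated density is $u_\ell$. By Lemma \ref{lem:words} and Proposition \ref{prop:coef}, the mean of the random measure converges to the stated limit in moments, and therefore weakly. By Lemma \ref{lem:conc}, the integral of a Lipschitz function against the random measure has variance $O(1/n)$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:path}}\label{app:path}
The relation between Chebyshev polynomials and non-backtracking walks is classical; see Sodin \cite{Sod}. We need only a one-sided form of it, which has a short proof.

Add an independent Gaussian diagonal to $W$ to obtain a GOE matrix with entries $\widetilde W_{ij}=w_{ij}g_{ij}$, where $w_{ij}=\sqrt{(1+\delta_{ij})/n}$. For polynomials $X,Y$ in the $g_{ij}$, write $X\preceq Y$ if all Hermite coefficients of $Y-X$ are nonnegative. For matrices this is meant entrywise. The cone $\{X\succeq0\}$ contains all monomials and is closed under products. It is also closed under $\partial_{ij}$ and $\partial_{ij}^*=g_{ij}-\partial_{ij}$, and its elements have nonnegative mean.

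For a matrix $X$ of polynomials define
\[
(\mathsf aX)_{ik}=\sum_jw_{ij}\partial_{ij}X_{jk},\qquad(\mathsf cX)_{ik}=\sum_jw_{ij}\partial_{ij}^*X_{jk},
\]
so that $\widetilde WX=\mathsf aX+\mathsf cX$. Since $\partial_e\partial_{e'}^*=\partial_{e'}^*\partial_e+\mathbb I_{e=e'}$ and $\sum_jw_{ij}^2\ge1$, we have $\mathsf a\mathsf cX\succeq X$ whenever $X\succeq0$. Abbreviate $U_\ell=U_\ell(\widetilde W)$. Then $U_1=\mathsf cU_0$. If $U_{\ell-1}\succeq0$ and $U_\ell\succeq\mathsf cU_{\ell-1}$, then
\[
U_{\ell+1}=\mathsf cU_\ell+(\mathsf aU_\ell-U_{\ell-1})\succeq\mathsf cU_\ell .
\]
By induction $U_\ell\succeq\mathsf c^\ell U_0$. An entry of $\mathsf c^\ell U_0$ is a positive combination of Hermite polynomials indexed by all walks of length $\ell$. Keeping only the self-avoiding walks gives $U_\ell\succeq T_{(\ell)}$. Removing the constraints in the definition of $T_{\bl,I}$ only adds monomials, so
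\[
0\preceq T_{\bl,I}\preceq T_{(\ell_1)}\otimes\dots\otimes T_{(\ell_h)}\preceq U_{\ell_1}\otimes\dots\otimes U_{\ell_h}.
\]
With $p=\lceil\log n\rceil$ it follows that
\[
\E\|T_{\bl,I}\|^{2p}\le\E\Tr(T_{\bl,I}T_{\bl,I}^\T)^p\le\E\prod_a\Tr U_{\ell_a}^{2p}\le n^h\E\prod_a\|U_{\ell_a}\|^{2p}.
\]
Let $y=(\|\widetilde W\|-2)_+$. From $U_\ell(z+z^{-1})=\sum_{j=0}^\ell z^{\ell-2j}$ and $2\cosh\theta\ge2+\theta^2$ we get $\|U_\ell\|\le(\ell+1)e^{\ell\sqrt y}$. Also $\mathbb P(y>x)\le2e^{-nx^2/4}$ \cite{DS}, so $\E e^{\lambda\sqrt y}\le C$ for $0\le\lambda\le n^{1/4}$. For large $n$ we have $2p|\bl|\le n^{1/4}$. Hence $\E\|T_{\bl,I}\|^{2p}\le Cn^h\prod_a(\ell_a+1)^{2p}$, and we take the $2p$-th root. \qed

\section{Proof of part 4 of Theorem \ref{thm:cw}}\label{app:ferro}
Let $\Omega$ be the set of maximizers on $[-1,1]$ of $\phi(a)=F(\beta Ja)-\beta Ja^2/2$. Dey and Kang \cite{DK} prove the asserted Gaussian limit whenever $\Omega=\{-a,a\}$ for some $a>0$. For $\beta\le1$ and $\beta J>1$ they also show that $0\notin\Omega$. For $\beta>1$, Pei \cite[Theorem 3.1]{Pei} proves that $F(h)-F(0)\sim h^2/(2\beta)$ as $h\to0$, so $0\notin\Omega$ when $J>1$. Since $\phi$ is even, it remains to show that $y\mapsto F(\sqrt y)$ is strictly concave.

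Fix $\zeta$. The spatial derivatives of $\Phi=\Phi_\zeta$ are bounded and continuous \cite{ACp}, and $w=\partial_x^3\Phi$ solves
\[
\partial_sw+\frac{\beta^2}2\Big(\partial_x^2w+2\zeta[0,s]\,\partial_x\Phi\,\partial_xw+6\zeta[0,s]\,\partial_x^2\Phi\;w\Big)=0 .
\]
We have $w(s,0)=0$, and $w(1,x)<0$ for $x>0$. The Feynman--Kac formula, for the diffusion killed at $0$, gives $w(0,x)<0$ for $x>0$. As $\partial_x\Phi(0,0)=0$, the ratio $\partial_x\Phi(0,x)/x$ is strictly decreasing on $(0,\infty)$. So $y\mapsto\Phi_\zeta(0,\sqrt y)$ is strictly concave. By \eqref{eq:parisi}, $F(\sqrt y)$ is an attained minimum of strictly concave functions, and is therefore strictly concave. \qed

\end{document}
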